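\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\bn}{\mathbf n}

\begin{document}

\title{One class of degree one makes the rational\\ Steenrod problem undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Quillen, every finite dimensional connected graded commutative $\Q$-algebra $A$ with $A^1=0$ is the rational cohomology of a space. We show that a single class of degree one destroys this result completely. For every recursively enumerable set $S\subset\Q$ there is a pencil of algebras $A_t$, with $\dim A_t^1=1$, such that $A_t$ is the cohomology of a space if and only if $t\in S$. In that case the space can be chosen finite, or nilpotent, with fundamental group $\Z$. Hence Steenrod's realization problem is undecidable over every field of characteristic zero, even in a fixed dimension. The same holds for the realization of Poincar\'e duality algebras by closed manifolds.
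\end{abstract}

\section*{Introduction}

Steenrod \cite{st} asked which graded commutative algebras are cohomology algebras of spaces. Over $\Q$, and for algebras of finite type with $A^0=\Q$ and $A^1=0$, Quillen \cite{qui} proved that all of them are. One associates to $A$ a free differential graded Lie algebra $L_A$, with quadratic differential dual to the product, and applies the realization functor $\langle\,\cdot\,\rangle_Q$.

F\'elix, Fuentes and Murillo \cite{ffm} showed that $\langle\,\cdot\,\rangle_Q$ is, up to homotopy, the restriction of the functor
$$
\langle L\rangle=\operatorname{Hom}_{\mathbf{cdgl}}(\mathfrak L_\bullet,L)
$$
of \cite{bfmt}, which is defined on all complete differential graded Lie algebras. Quillen's construction thus makes sense when $A^1\neq0$, and one would like to know what remains of his theorem.

Two kinds of difficulties are known. First, the realization of the Lie model of a space is its Bousfield--Kan completion \cite{ffm2}, and this may have too much homology. It does for $S^1\vee S^1$, by Ivanov and Mikhailov \cite{im}, and for $S^1\vee S^n$, by Golub \cite{go}.\footnote{Theorem 1.1 of \cite{zh}, in the version of September 2024, would imply that every algebra is realizable. It is incompatible with \cite{im} and \cite{go}; its proof exchanges the chain functor with an inverse limit.} This shows that one construction fails, but does not exclude others. Second, cohomology jump loci prevent certain differential algebras from being models of \emph{finite} complexes \cite{dps,bw,su}. These obstructions concern a chosen model and not the cohomology algebra alone.

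We prove that no construction and no effective list of obstructions can settle the problem. By an \emph{algebra} we mean a finite dimensional connected graded commutative algebra. A \emph{pencil} is a family of algebra structures $m_0+tm_1$, $t\in\Q$, on a fixed rational graded vector space.

\begin{theorem}\label{intro}
Let $S\subset\Q$ be recursively enumerable. There is a pencil of algebras $A_t$, with $\dim A_t^1=1$, for which the following are equivalent:
\begin{itemize}
\item[(a)] $t\in S$.
\item[(b)] $A_t\cong H^*(X;\Q)$ for a finite complex $X$ with $\pi_1X=\Z$.
\item[(c)] $A_t\cong H^*(X;\Q)$ for a nilpotent complex $X$ with finite skeleta and $\pi_1X=\Z$.
\item[(d)] $A_t\otimes k\cong H^*(X;k)$ for some space $X$ and some field $k$ of characteristic zero.
\end{itemize}
\end{theorem}

For instance, there is a pencil whose members are cohomology algebras exactly when $t$ is prime. Taking $S$ non recursive shows that the rational Steenrod problem is undecidable. By Quillen's theorem, the condition $\dim A^1=1$ is optimal. In the last section we obtain the corresponding statement for closed manifolds, in contrast with the simply connected theory of Sullivan and Barge \cite{sul,ba}.

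The proof studies the local system $e^{sx}$ over $k[[s]]$, where $x$ spans $A^1$. We show that, in any space with the given cohomology, a certain class cannot be deformed to all orders in $s$. The reason is that $s$ is transcendental over $k(e^s)$. The products of $A$ propagate this failure to other classes, and force the orders at which they are obstructed to solve a prescribed Diophantine system. Conversely, a solution of the system gives a nilpotent Sullivan model.

Several ingredients have precedents. The obstructions to deforming a class are the Massey products of Novikov theory \cite{fa,ps}. The gap between power series and exponentials is also what drives \cite{im,go,dps,bw}, and the use of derivations to exploit it goes back to Ax \cite{ax}. Denef and Lipshitz \cite{dl} encoded integers as orders of power series to prove undecidability for differential equations. Diophantine equations were brought into rational homotopy theory by Anick \cite{an}, for Poincar\'e series of loop spaces; see Manin \cite{ma} for the extension problem.

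\section{Preliminaries}

Throughout, $k$ is a field of characteristic zero, spaces are path connected and cohomology is singular. If $H^j(X;k)$ is finite dimensional, so is $H_j(X;\Q)$, and then $H^j(X;k)=H^j(X;\Q)\otimes k$.

Replace $X$ by a reduced simplicial set, use normalized cochains and write $H=H^*(X;k)$. Fix $x\in H^1$, regarded as a $1$-cocycle and as a homomorphism $\pi_1X\to k$. Let $R=k[[s_1,\dots,s_l]]$ and let $\xi\in R$ have no constant term. We denote by $R_\xi$ the local system in which $g\in\pi_1X$ acts as $e^{\xi x(g)}$, and use the same notation for $R$-algebras. Multiplication gives cup products
$$
H^*(X;R_\xi)\otimes H^*(X;R_{\xi'})\longrightarrow H^*(X;R_{\xi+\xi'}),
$$
which are associative and graded commutative. In particular, each $H^*(X;R_\xi)$ is an $H$-module.

Write $\OO$ for the local system $k[[s]]_s$. Its cochain complex is $C^*(X;k)[[s]]$, with differential
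$$
\delta_sc=\delta c+(e^{sx}-1)\cup c.
$$
Choose a contraction of $C^*(X;k)$ onto $H$. As $\delta_s-\delta$ is divisible by $s$, the perturbation lemma \cite{gu} gives a $k[[s]]$-linear homotopy equivalence between this complex and a \emph{minimal complex}
\begin{equation}\label{minimal}
(H[[s]],D),\qquad Da\equiv s\,xa \pmod{s^2},\quad a\in H.
\end{equation}
It induces the identity of $H$ modulo $s$. Reducing modulo $s^n$ computes $H^*(X;\OO/s^n)$, and replacing $s$ by $\xi$ computes $H^*(X;R_\xi)$.

Let $\mathcal Z\subset H$ be the image of the reduction $H^*(X;\OO)\to H$. We say that its elements \emph{lift}. Let $\mathcal B\subset H$ be the image of the torsion submodule of $H^*(X;\OO)$. Both are ideals of $H$, and $x\mathcal Z=0$. In the minimal complex, $\mathcal Z$ is the reduction of $\ker D$ and $\mathcal B$ is the reduction of the saturation of $\operatorname{im}D$. Hence, when $H^j$ and $H^{j+1}$ are finite dimensional,
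\begin{equation}\label{rank}
\dim\mathcal B^{j+1}=\operatorname{rank}D|_{H^j[[s]]}=\dim H^j-\dim\mathcal Z^j.
\end{equation}

For $n\ge1$ consider the maps
$$
H^j\xrightarrow{\ \iota\ }H^j(X;\OO/s^n)\xrightarrow{\ \beta\ }H^{j+1},
$$
where $\iota$ is induced by multiplication by $s^{n-1}$, and $\beta$ is the Bockstein of $0\to k\to\OO/s^{n+1}\to\OO/s^n\to0$. Both are right $H$-linear, and $\beta\iota(a)=xa$. The next formula makes the integer $n$ visible in a cup product.

\begin{lemma}\label{order}
Suppose that $\gamma\in H^j$ does not lift. Then there are $n\geq1$, a class $\tilde\gamma\in H^j(X;\OO/s^n)$ reducing to $\gamma$, and a nonzero $\lambda\in\mathcal B^{j+1}$ such that
$$
\beta\tilde\gamma=\lambda\qquad\text{and}\qquad x\tilde\gamma=n\,\iota(\lambda).
$$
\end{lemma}

\begin{proof}
Write $D\gamma=s^n\lambda(s)$ with $\lambda=\lambda(0)\ne0$. Transporting this identity to cochains gives $\delta_sc=s^nl$, where $c$ and $l$ reduce to representatives of $\gamma$ and $\lambda$. Then $l$ is a cocycle whose class is torsion, so $\lambda\in\mathcal B$. If $\tilde\gamma$ is the class of $c$ modulo $s^n$, then $\beta\tilde\gamma=\lambda$.

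The derivative of $\delta_s$ with respect to $s$ is $c\mapsto(xe^{sx})\cup c$. This is the cup product of the untwisted cocycle $x$ with the twisted cochain $c$, which we write $x\cdot c$. Differentiating $\delta_sc=s^nl$ gives
$$
x\cdot c+\delta_s\Bigl(\frac{dc}{ds}\Bigr)\equiv ns^{n-1}l\pmod{s^n}.\qedhere
$$
\end{proof}

Next, let $y\in H^3(X;\Q)$ and let $i\colon F\to X$ be the homotopy fibre of the corresponding map $X\to K(\Q,3)$. For any local system $U$ of $\Q$-vector spaces on $X$, the Serre spectral sequence has two columns and yields the Wang sequence
\begin{equation}\label{wang}
\cdots\to H^j(X;U)\xrightarrow{i^*}H^j(F;U)\xrightarrow{\ \theta\ }H^{j-2}(F;U)\xrightarrow{\ \kappa\ }H^{j+1}(X;U)\to\cdots
\end{equation}
It is natural for all morphisms of local systems, $\theta$ is a derivation for cup products, and $\kappa(i^*a)=\pm ya$.

Finally, we recall how to produce spaces. Given a CW complex $X$ and $m\ge2$, let $X[m]$ consist of the $m$-skeleton and a set of $(m+1)$-cells whose boundaries form a basis of the rational $m$-boundaries. Then
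\begin{equation}\label{trunc}
\pi_1X[m]=\pi_1X,\qquad H^*(X[m];k)=H^*(X;k)/H^{>m}(X;k).
\end{equation}

\begin{lemma}\label{realize}
Let $(C,d_C)$ be a commutative differential graded $\Q$-algebra with $C^0=\Q$, $C^1=0$ and $H(C)$ finite dimensional. Let $\partial$ be a locally nilpotent derivation of degree zero commuting with $d_C$, and set
$$
E=(\Lambda(x)\otimes C,\ d=d_C-x\partial),\qquad |x|=1.
$$
Then $H(E)$ is the rational cohomology algebra of a nilpotent complex with finite skeleta, and also of a finite complex, both with fundamental group $\Z$.
\end{lemma}

\begin{proof}
The filtration by the kernels of the powers of $\partial$ shows that $E$ is semifree over $\Lambda(x)$. Therefore, if $\Lambda(x)\otimes\Lambda Y\to E$ is a relative minimal model, the induced map $\Lambda Y\to C$ is a quasi-isomorphism \cite[\S6 and \S14]{fht}. Thus $Y$ has finite type and $Y=Y^{\geq2}$.

A Sullivan algebra of finite type is a model of a tower of principal $K(\Z,j)$-fibrations, one for each generator \cite{sul}: at each stage one rescales the generator so that its differential represents an integral class. Here the resulting space $X$ is nilpotent, has finitely generated homotopy groups, and $\pi_1X=\Z$. By \cite{wa} we may assume that it has finite skeleta. Since $H(E)$ is finite dimensional, $X[m]$ is a finite complex with the same cohomology for large $m$.
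\end{proof}

\section{The proof and consequences}

Fix polynomials $P_1,\dots,P_m\in\Q[T_1,\dots,T_r]$ and an integer $\ell\ge1$ bounding their degrees. Let $V$ be the space of polynomials of degree at most $\ell$. In what follows $1\le i\le r$, $\mu$ runs over the monomials of degree less than $\ell$, and $G=200r+300$. The degrees chosen below only serve to keep the pieces apart. We define an algebra
$$
A=A(P_1,\dots,P_m)=A_0\oplus W\oplus xW\oplus N.
$$

The first summand is the algebra $A_0=\Lambda(x,y)\oplus I$, with $|x|=1$ and $|y|=3$. The ideal $I$ is the free module over $\Lambda(y)\otimes\Q[\varepsilon]/(\varepsilon^2)$, where $|\varepsilon|=-2$, with basis
$$
\tau^j,\ \eta_j\qquad(j=1,2,3),\qquad |\tau^j|=8j,\quad|\eta_j|=8j+1.
$$
The product of $I$ is bilinear over this ring and is given by the powers of $\tau$, with $\tau^4=0$, and by $\eta_jI=0$. The class $x$ acts on $I$ as $-\varepsilon y$. Note that $A_0$ vanishes above degree $28$. We write
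$$
\alpha=\varepsilon\tau,\qquad e=\varepsilon\eta_1,
$$
for the generators in degrees $6$ and $7$.

The space $W$ has the basis
$$
\begin{array}{c|ccccc}
&w_i&v_i&c_i&b_{i\mu}&p_j\ (1\le j\le m)\\ \hline
\text{degree}&40&79&200i+73&G-200i&G-6
\end{array}
$$
and $xW$ is a copy of $W$ shifted up by one. The space $N$ is spanned by
$$
\begin{array}{c|ccccccc}
&\gamma_i&q_i,\,q_i'&q_i''&\rho_i&\rho_i'&\zeta_i&\zeta_i'\\ \hline
\text{degree}-200i&0&1&2&40&41&79&80
\end{array}
$$
together with a space $V'$ of dimension $\dim V-1$ in degree $G$, the space $V$ in degree $G+1$, and an element $z$ of degree $G+2$. In each degree occupied by $N$, the other summands of $A$ vanish.

Besides the products in $A_0$ and the products $x\cdot g=xg$ for $g\in W$, we set
\begin{equation}\label{products}
\begin{gathered}
w_i^2=xv_i,\qquad x\rho_i=q_i'w_i=\rho_i',\qquad \gamma_iv_i=\zeta_i,\qquad q_iv_i=\rho_iw_i=ec_i=\zeta_i',\\
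q_ib_{i\mu}=\mu T_i\in V,\qquad q_i'b_{i\mu}=-\mu\in V,\qquad ep_j=P_j\in V.
\end{gathered}
\end{equation}
All other products of basis elements of positive degree are zero, except those imposed by graded commutativity. The elements $xg$ and the values in \eqref{products} annihilate $A^+$, and $e$ is indecomposable in $A_0$. Thus a product of three elements of positive degree vanishes in both bracketings unless it lies in $A_0$, and $A$ is associative.

Theorem \ref{intro} will be deduced from the following more precise result.

\begin{theorem}\label{main}
Let $A=A(P_1,\dots,P_m)$.
\begin{itemize}
\item[(1)] If the $P_j$ have a common zero $\bn\in\Z^r$ with all $n_i\ge3$, then $A$ is the rational cohomology of a nilpotent complex with finite skeleta, and of a finite complex, both with fundamental group $\Z$.
\item[(2)] If $A\otimes k\cong H^*(X;k)$ for some space $X$, then the $P_j$ have a common zero in $\Z^r$.
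\end{itemize}
\end{theorem}

\begin{proof}
Steps (i) and (ii) prove (1), and steps (iii) and (iv) prove (2).

\medskip
{\em (i) A model associated to a solution.} Let $M=\max n_i$. Identify $V'$ with the hyperplane of those $P\in V$ with $P(\bn)=0$, and write $P^\flat\in V'$ for the element corresponding to $P$. With $|u|=0$ and $|h_i|=79$, set
$$
J=\Lambda(y)\otimes\Q[\varepsilon]/(\varepsilon^2)\otimes\bigoplus_{j=1}^3\Q[u]_{\le jM}\,\tau^j,
$$
$$
C=\Lambda(y)\oplus J\oplus W\oplus\operatorname{span}\{h_i,w_i^2\}\oplus N[u].
$$
Let $\partial=d/du$ on $J$ and $N[u]$, and let $\partial h_i=v_i$. Let $d_C=-\varepsilon y\partial$ on $J$, and let $d_Ch_i=w_i^2$. Both maps vanish on $\Lambda(y)$, on $W$ and on the $w_i^2$.

We use the notation $\nu\mapsto\partial^a\nu'$ for the operator $f\nu\mapsto(\partial^af)\nu'$, $f\in\Q[u]$. Basis elements not listed are sent to zero. On $N[u]$ the differential $d_C$ is
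$$
\begin{gathered}
\gamma_i\mapsto\partial^{n_i}(q_i+n_iq_i'),\qquad q_i\mapsto n_i\partial^2q_i'',\qquad q_i'\mapsto-\partial^2q_i'',\\
\rho_i\mapsto\partial\rho_i',\qquad \zeta_i\mapsto\partial^{n_i}\zeta_i',\qquad P^\flat\mapsto\partial^2P,\qquad P\mapsto P(\bn)\,\partial^3z .
\end{gathered}
$$
This matrix of polynomials in $\partial$ has square zero and defines an exact complex over the field $\Q(\partial)$. A nonzero polynomial in $\partial$ acts on $\Q[u]$ surjectively with finite dimensional kernel. Hence $H(N[u],d_C)$, and therefore $H(C)$, is finite dimensional.

Give $\Lambda(y)\oplus J$ its natural product, with $\tau^4=0$, and set $w_i\cdot w_i=w_i^2$. The elements of $W$ multiply on the right as follows:
$$
\begin{array}{ll}
w_i:&\gamma_i\mapsto n_i\partial^{n_i-1}\rho_i,\qquad q_i'\mapsto\rho_i',\qquad\rho_i\mapsto\zeta_i';\\[3pt]
v_i:&\gamma_i\mapsto\zeta_i,\qquad q_i\mapsto\zeta_i';\\[3pt]
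b_{i\mu}:&\gamma_i\mapsto\partial^{n_i-2}\bigl(\mu(T_i-n_i)\bigr)^\flat,\quad q_i\mapsto\mu T_i,\quad q_i'\mapsto-\mu,\quad q_i''\mapsto\mu(\bn)\,\partial z;\\[3pt]
c_i:&\alpha\mapsto\partial^{M+1-n_i}\zeta_i;\\[3pt]
p_j:&\alpha\mapsto\partial^{M-1}P_j^\flat .
\end{array}
$$
The last two operators are defined on the summand $\Q[u]_{\le M}\,\varepsilon\tau$ of $J$ and vanish on the other summands. The last one makes sense because $P_j(\bn)=0$. For $\nu\in N[u]$, set
$$
\nu\cdot w_i^2=(\nu w_i)w_i,\qquad \nu\cdot h_i=u\,(\nu v_i).
$$
The remaining products of elements of positive degree are zero or are given by graded commutativity.

The only nonzero composite of two of these operators is that of $w_i$ with itself. Also, $c_i$ and $p_j$ kill the decomposables of $\Lambda(y)\oplus J$. It follows that $C$ is associative.

Inspection of the table shows that each operator coming from $W$ commutes with $\partial$ and with $d_C$. For $c_i$ and $p_j$ one uses that $\partial^{M+1}=0$ on $\Q[u]_{\le M}$. This is the Leibniz rule for products with $W$, and it implies the rule for products with $w_i^2$. As for $h_i$, let $d_C'$ be the derivative of the matrix $d_C$ with respect to $\partial$. Since $[\partial,u]=1$,
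$$
\partial(\nu h_i)=(\partial\nu)h_i+\nu v_i,\qquad d_C(\nu h_i)=(d_C\nu)h_i+d_C'(\nu v_i).
$$
The two operators $\nu\mapsto d_C'(\nu v_i)$ and $\nu\mapsto(-1)^{|\nu|}\nu w_i^2$ coincide, both being $\gamma_i\mapsto n_i\partial^{n_i-1}\zeta_i'$. Hence $\partial$ and $d_C$ are commuting derivations, and Lemma \ref{realize} applies to $E=\Lambda(x)\otimes C$.

\medskip
{\em (ii) The cohomology algebra of $E$ is $A$.} Write $u^{(a)}=u^a/a!$. The complex $E$ is the direct sum of $\Lambda(x,y)$ and three further subcomplexes.

On $\Lambda(x)\otimes J$ the differential is $-\omega\partial$, where $\omega=x+\varepsilon y$. Its cohomology is therefore free over $\Lambda(y)\otimes\Q[\varepsilon]/(\varepsilon^2)$ on the classes of
$$
\tau^j\qquad\text{and}\qquad\eta_j=\omega u^{(jM)}\tau^j ,
$$
and $\omega$ acts on it as zero. We have $\eta_j\eta_{j'}=0$ because $\omega^2=0$. The product $\tau^{j'}\eta_j$ is exact because $jM<(j+j')M$. This gives $A_0$.

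On $\Lambda(x)\otimes(W\oplus\operatorname{span}\{h_i,w_i^2\})$ we have $dh_i=w_i^2-xv_i$ and $d(xh_i)=-xw_i^2$. The cohomology is $W\oplus xW$, and $w_i^2=xv_i$ holds in it.

On $N[u]$ the map $\partial$ is onto with kernel $N$, on which $d_C$ vanishes. So the inclusion $N\to\Lambda(x)\otimes N[u]$ is a quasi-isomorphism. For $\nu\in N$, the formula $d(u\nu)=d_C(u\nu)-x\nu$ shows that $x[\nu]$ is given by the linear terms of the matrix $d_C$. Thus $x\rho_i=\rho_i'$, and $x$ kills the other basis elements. The products $N\cdot W$ are given by the constant terms in the table. As $n_i\ge3$, they are those of \eqref{products}.

It remains to compute $I\cdot W$. The class $\alpha$ is killed by $c_i$ and $p_j$, since the exponents of $\partial$ are positive. The class $e$ is represented by $xu^{(M)}\varepsilon\tau$, so $ec_i$ and $ep_j$ are represented by $xu^{(n_i-1)}\zeta_i$ and $xuP_j^\flat$. The identities
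$$
d\bigl(u^{(n_i)}\zeta_i\bigr)=\zeta_i'-xu^{(n_i-1)}\zeta_i,\qquad d\bigl(u^{(2)}P_j^\flat\bigr)=P_j-xuP_j^\flat
$$
give $ec_i=\zeta_i'$ and $ep_j=P_j$. The other products of the chosen representatives vanish in $E$, and those involving $xW$ are determined by associativity. Hence $H(E)\cong A$, which proves (1).

\medskip
{\em (iii) Each $\gamma_i$ determines an integer.} Assume now that $H^*(X;k)=A\otimes k$, and twist by the class $x$. The key input is Lemma \ref{key} below, which says that $\alpha$ does not lift. By \eqref{rank}, $e\in\mathcal B$.

Fix $i$ and drop it from the notation. As $\mathcal B$ is an ideal, $\zeta'=ec\in\mathcal B$, so $\zeta$ does not lift by \eqref{rank}. As $\mathcal Z$ is an ideal and $\zeta=\gamma v$, neither does $\gamma$. Let $n$, $\tilde\gamma$ and $\lambda=aq+a'q'\neq0$ be given by Lemma \ref{order}. We claim that $a'=na$.

Since $x\rho=\rho'$, in the minimal complex $D\rho$ is $s\rho'$ times a unit. Therefore $H^{|\rho|}(X;\OO/s^n)$ is spanned by $\iota(\rho)$. Now
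$$
\beta(\tilde\gamma w)=\lambda w=a'\rho'\qquad\text{and}\qquad\beta\iota(\rho)=x\rho=\rho',
$$
so that $\tilde\gamma w=a'\iota(\rho)$. Using $w^2=xv$, the fact that $\gamma$ has even degree, and Lemma \ref{order}, we obtain
$$
a'\iota(\zeta')=\tilde\gamma w^2=(x\tilde\gamma)v=n\,\iota(\lambda v)=na\,\iota(\zeta').
$$
Moreover $\iota(\zeta')\ne0$. Indeed, $\tilde\gamma v$ reduces to $\zeta$, so $D\zeta\equiv0$ modulo $s^n$, and the minimal complex modulo $s^n$ has no nonzero boundaries in the degree of $\zeta'$. This proves the claim. In particular $a\neq0$, and we have found integers $n_1,\dots,n_r$ with
$$
q_i+n_iq_i'\in\mathcal B .
$$

\medskip
{\em (iv) These integers solve the system.} The ideal $\mathcal B$ contains the polynomials
$$
(q_i+n_iq_i')b_{i\mu}=\mu(T_i-n_i),
$$
which span the hyperplane of $V\otimes k$ of polynomials vanishing at $\bn=(n_1,\dots,n_r)$. By \eqref{rank},
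$$
\dim\mathcal B^{G+1}\le\dim V'=\dim V-1,
$$
so $\mathcal B^{G+1}$ equals this hyperplane. It also contains $ep_j=P_j$. Hence $P_j(\bn)=0$ for all $j$.
\end{proof}

\begin{lemma}\label{key}
If $H^*(X;k)=A\otimes k$, then $\alpha$ does not lift to $H^6(X;\OO)$.
\end{lemma}

\begin{proof}
Suppose that it does. The classes $x$ and $y$ span $H^1(X;k)$ and $H^3(X;k)$, so they are scalar multiples of rational classes. Rescaling them, and $s$, we assume that they are rational. The only facts about multiplication by $x$ that we use are
\begin{equation}\label{xfacts}
x\tau\ne0,\qquad x\eta_1\ne0,\qquad x\cdot y\varepsilon\tau=0.
\end{equation}

Let $F$ be the fibre of $y\colon X\to K(\Q,3)$. In degrees less than $40$ the algebra $A$ is $A_0$, which is free over $\Lambda(y)$. Induction on the degree in \eqref{wang} shows that, in degrees at most $28$, the map $i^*\colon A\otimes k\to H^*(F;k)$ is onto with kernel generated by $y$. Indeed, if this holds below degree $j$, then $\kappa$ is injective on $H^{j-2}(F;k)$ and $\theta$ vanishes on $H^j(F;k)$. Thus $H^*(F;k)$ is zero in degrees $5$, $13$ and $21$, and it is one dimensional in the following degrees:
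$$
\begin{array}{c|cccccc}
\text{degree}&6&7&8&9&14&22\\ \hline
\text{generator}&\varepsilon\tau&\varepsilon\eta_1&\tau&\eta_1&\varepsilon\tau^2&\varepsilon\tau^3
\end{array}
$$
Also,
\begin{equation}\label{thetazero}
\theta=0\quad\text{on }H^{24}(F;U)\text{ for every constant system $U$ of $k$-vector spaces.}
\end{equation}

\medskip
{\em (i) Two twisted classes on $F$.} Let $\alpha_0\in H^6(F;\OO)$ be the restriction of a lift of $\alpha$. The minimal complex of $F$ shows that $H^6(F;\OO)$ is free on $\alpha_0$ and that $H^7(F;\OO)$ is torsion free.

We check that $\tau$ lifts on $F$. If not, by \eqref{rank} there is a torsion class $\tilde\eta\in H^9(F;\OO)$ reducing to $\eta_1$. Then $\theta\tilde\eta$ is torsion, hence zero, and $\tilde\eta$ comes from $H^9(X;\OO)$. So a class of the form $\eta_1+a\,y\varepsilon\tau$, $a\in k$, lifts on $X$ and is killed by $x$. This contradicts \eqref{xfacts}.

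Choose then $\alpha_1\in H^8(F;\OO)$ reducing to $\tau$, and write
$$
\theta\alpha_1=\varphi(s)\,\alpha_0,\qquad\varphi\in k[[s]].
$$
Here $\varphi\ne0$. Otherwise $\alpha_1$ would come from $X$, so $\tau$ would lift on $X$ and $x\tau=0$.

\medskip
{\em (ii) A normalization.} Substituting $s_l$ for $s$ gives classes $\alpha_0(s_l)$ and $\alpha_1(s_l)$ with coefficients in $R_{s_l}$, where $R$ is a power series ring in $s_1,s_2$ or in $s_1,s_2,s_3$. By the minimal complex, $H^{14}(F;R_\xi)$ and $H^{22}(F;R_\xi)$ embed in $R$ for every $\xi$. Any class in these modules with nonzero reduction is therefore a free generator. Hence
$$
\alpha_1(s_1)\alpha_0(s_2)=\Gamma(s_1,s_2)\,\alpha_0(s_1)\alpha_1(s_2)
$$
for a series $\Gamma$ with $\Gamma(0,0)=1$. Consider the three products of one $\alpha_0$ and two $\alpha_1$ in the variables $s_1,s_2,s_3$. They are free generators in degree $22$, and comparing them gives
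$$
\Gamma(s_1,s_3)=\Gamma(s_1,s_2)\,\Gamma(s_2,s_3).
$$
So $\Gamma(s_1,s_2)=g(s_1)/g(s_2)$, with $g(s)=\Gamma(s,0)$. Replacing $\alpha_0$ by $g\alpha_0$, and $\varphi$ by $\varphi/g$, we may assume that
\begin{equation}\label{symmetric}
\alpha_1(s_1)\alpha_0(s_2)=\alpha_0(s_1)\alpha_1(s_2).
\end{equation}

\medskip
{\em (iii) The series $\varphi$ is linear.} From now on $s_3=-s_1-s_2$, so that triple products in $s_1,s_2,s_3$ have constant coefficients. Put
$$
\Omega=\alpha_0(s_1)\alpha_1(s_2)\alpha_1(s_3)\in H^{22}(F;k)\otimes k[[s_1,s_2]].
$$
This is $\varepsilon\tau^3$ times a unit. By \eqref{thetazero} and \eqref{symmetric},
$$
0=\theta\bigl(\alpha_1(s_1)\alpha_1(s_2)\alpha_1(s_3)\bigr)=\bigl(\varphi(s_1)+\varphi(s_2)+\varphi(s_3)\bigr)\,\Omega.
$$
In particular $2\varphi(s)+\varphi(-2s)=0$. As $2+(-2)^j$ vanishes only for $j=1$, we get $\varphi(s)=as$ with $a\in k$, $a\ne0$.

\medskip
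{\em (iv) The contradiction.} The series $s_1$ and $e^{s_1}$ are algebraically independent over $k$. So $s_1$ is transcendental over the subfield $k(e^{qs_1}:q\in\Q)$ of $k((s_1))$. In characteristic zero there is then a derivation $\Delta$ of $k((s_1))$ which vanishes on this subfield and satisfies $\Delta s_1=1$. Extend it coefficientwise to a derivation of the field
$$
K=k((s_1))((s_2))\supset k[[s_1,s_2]].
$$
It vanishes on $k((s_2))$. Since $x$ takes rational values, $\Delta$ is an endomorphism of each of the local systems $K_{s_1}$, $K_{s_2}$ and $K_{s_1+s_2}$. It therefore acts on their cohomology, commutes with $\theta$, and satisfies the Leibniz rule for cup products. It kills $\alpha_0(s_2)$ and $\alpha_1(s_2)$.

Set $\psi_j=\Delta\bigl(\alpha_j(s_1)\bigr)\in H^*(F;K_{s_1})$ for $j=0,1$. Applying $\Delta$ to the identity $\theta\alpha_1(s_1)=as_1\alpha_0(s_1)$ and to \eqref{symmetric} gives
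$$
\theta\psi_1=a\,\alpha_0(s_1)+as_1\psi_0,\qquad \psi_1\,\alpha_0(s_2)=\psi_0\,\alpha_1(s_2).
$$
By \eqref{symmetric} we also have $\alpha_1(s_2)\alpha_0(s_3)=\alpha_0(s_2)\alpha_1(s_3)$. The class $\psi_1\alpha_1(s_2)\alpha_1(s_3)$ has degree $24$ and constant coefficients $K$. Thus, by \eqref{thetazero},
$$
\begin{aligned}
0&=\theta\bigl(\psi_1\,\alpha_1(s_2)\alpha_1(s_3)\bigr)\\
&=a\Omega+as_1\,\psi_0\,\alpha_1(s_2)\alpha_1(s_3)+as_2\,\psi_1\,\alpha_0(s_2)\alpha_1(s_3)+as_3\,\psi_1\,\alpha_1(s_2)\alpha_0(s_3)\\
&=a\Omega+a(s_1+s_2+s_3)\,\psi_1\,\alpha_0(s_2)\alpha_1(s_3)\\
&=a\Omega .
\end{aligned}
$$
But $a\ne0$, and $\Omega$ is nonzero in $H^{22}(F;K)=H^{22}(F;k)\otimes K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}, every recursively enumerable subset of $\Z^2$ is the projection of the set of integer zeros of a polynomial with integer coefficients. Let $Q(a,b,z_1,\dots,z_l)$ be such a polynomial for the set
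$$
\{(a,b)\in\Z^2: b\ge1,\ a/b\in S\}.
$$
Replace each of $a,b,z_1,\dots,z_l$ by the difference of two new variables $T_i$. Let $P_1$ and $P_{2,t}$ be the polynomials obtained in this way from $Q$ and from $tb-a$.

They have a common integer zero if and only if $t\in S$. Adding the same integer to all coordinates of a zero gives another zero, so there is then one with all $n_i\ge3$. Put $A_t=A(P_1,P_{2,t})$, with $\ell$ independent of $t$. Only the product $ep_2$ depends on $t$, and it does so affinely. By Theorem \ref{main}, (a) implies (b) and (c), and (d) implies (a). Each of (b) and (c) trivially implies (d).
\end{proof}

\begin{corollary}\label{undecidable}
There is a finite dimensional rational graded vector space $A$, with $\dim A^1=1$, with the following property. For every field $k$ of characteristic zero, no algorithm decides, given an algebra structure on $A$, whether $A\otimes k$ is the cohomology algebra of a space. The same holds for finite complexes and for nilpotent spaces.
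\end{corollary}

\begin{proof}
Apply Theorem \ref{intro} to a recursively enumerable set which is not recursive.
\end{proof}

For finite complexes, the theorem describes all the sets that can occur.

\begin{corollary}
A subset of $\Q$ is the set of parameters at which some pencil of algebras is the rational cohomology of a finite complex if and only if it is recursively enumerable.
\end{corollary}

\begin{proof}
One implication is Theorem \ref{intro}. For the other, enumerate the triples formed by a rational number $t$, a finite simplicial complex $X$ and a graded linear map $A_t\to H^*(X;\Q)$. Whether such a map is an algebra isomorphism is a finite computation.
\end{proof}

\begin{remark}
The minimal Lie model of a space $X$ is generated by the desuspension of $\widetilde H_*(X;\Q)$, and the quadratic part of its differential is dual to the cup product \cite{bfmt}. The completed Quillen construction $L_{A_t}$ is finitely generated and has exactly one generator of degree zero. Theorem \ref{intro} says that its differential is the quadratic part of the minimal model of a space if and only if $t\in S$. Without generators of degree zero this is always the case, the space being $\lang\!\!\!\phantom{.}L_A\rangle\simeq\langle L_A\rangle_Q$ by \cite{qui,ffm}. With one such generator, neither a change of realization functor nor a perturbation of the differential can restore Quillen's theorem.
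\end{remark}

\section{Extending the result to closed manifolds}

By the theorem of Sullivan and Barge \cite{sul,ba}, if $n\ge5$ is not divisible by $4$, every rational Poincar\'e duality algebra of formal dimension $n$ with $A^1=0$ is the cohomology of a closed smooth manifold. The classical thickening construction transfers our results to this setting.

Given an algebra $A$ with $A^{>m}=0$, $m\ge2$, and an integer $n\ge2m+4$, let $A\langle n\rangle$ be the square zero extension of $A$ by its dual module, with $(A^j)^\vee$ placed in degree $n-j$. This is a Poincar\'e duality algebra of formal dimension $n$, and it agrees with $A$ in degree one.

\begin{proposition}\label{manifold}
If $A$ is the rational cohomology of a finite complex $X$, then $A\langle n\rangle$ is that of a closed, smooth, stably parallelizable $n$-manifold with fundamental group $\pi_1X$. If $A\langle n\rangle\otimes k$ is the cohomology of a space, so is $A\otimes k$.
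\end{proposition}

\begin{proof}
By \eqref{trunc} we may assume that $X$ is a finite simplicial complex of dimension at most $m+1$. Embed it in $\mathbb R^{n+1}$, and let $Y$ be the boundary of a smooth regular neighbourhood. The neighbourhood is obtained from $Y$ by attaching cells of dimension at least $n-m$. Hence $\pi_1Y=\pi_1X$, and the algebra map $A\to H^*(Y;\Q)$ is an isomorphism in degrees at most $n/2$. By Poincar\'e duality, the remaining cohomology is the dual module of $A$. It lies in degrees at least $n-m>n/2$, so its square is zero.

For the second assertion, replace the space by a CW complex $Y$ and take $Y[m]$.
\end{proof}

\begin{corollary}
Let $S\subset\Q$ be recursively enumerable. For every sufficiently large $n$ there is a pencil of Poincar\'e duality algebras $B_t$ of formal dimension $n$, with $\dim B_t^1=1$, such that:
\begin{itemize}
\item[(1)] If $t\in S$, then $B_t$ is the rational cohomology of a closed smooth $n$-manifold with fundamental group $\Z$.
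\item[(2)] If $t\notin S$, then $B_t\otimes k$ is not the cohomology of any space, for any field $k$ of characteristic zero.
\end{itemize}
In particular, in all large dimensions it is undecidable whether a rational Poincar\'e duality algebra is the rational cohomology, or a rational form of the de Rham cohomology, of a closed manifold with fundamental group $\Z$.
\end{corollary}

\begin{proof}
Take $B_t=A_t\langle n\rangle$ and combine Theorem \ref{intro} with Proposition \ref{manifold}.
\end{proof}

\begin{example}
Let $r=2$, $\ell=1$ and $A_t=A(T_1-T_2-t)$. This is a pencil of algebras of dimension $68$ and top degree $702$. By Theorem \ref{main}, $A_t$ is the rational cohomology of a space if and only if $t$ is an integer. For $n\ge1408$, the Poincar\'e duality algebra $A_t\langle n\rangle$ is the cohomology of a closed manifold when $t\in\Z$, and of no space at all when $t\notin\Z$.
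\end{example}

\end{document}
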